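\documentclass[twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\PMap}{PMap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\inter}{int}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\I}{\mathcal I}
\newcommand{\W}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
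\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}

\begin{document}

\title[Quasi-isometric rigidity for surface mapping class groups]
{Quasi-isometric rigidity for infinite-type surface mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a stable infinite-type surface of finite genus $g$ with
$n\geq2$ maximal ends, all of one type, where $2g+n\geq5$. We prove that
every coarse equivalence from $\Map(S)$ to the mapping class group of
another such surface is close to the isomorphism induced by a
homeomorphism. In particular, in this range, surfaces with finite genus
and countably many ends are determined by the coarse geometry of their
mapping class groups, and boundedly generated mapping class groups have
uncountably many quasi-isometry types.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $S$ be a connected orientable surface of infinite type, without
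boundary. We say that $S$ has \textit{signature $(g,n)$} if it is stable,
has finite genus $g$, and has exactly $n<\infty$ maximal ends, all of the
same type (Section~\ref{sec:ends}). The signature is
\textit{non-exceptional} if $n\geq2$ and $2g+n\geq5$. In this case
$\Map(S)$ is a locally bounded Polish group, and we give it Rosendal's
canonical coarse structure \cite{rosendal}.

\begin{theorem}\label{thm:main}
Let $S$ and $S'$ have non-exceptional signatures and let
$\Phi:\Map(S)\to\Map(S')$ be a coarse equivalence. Then there is a
homeomorphism $h:S\to S'$, unique up to isotopy, such that $\Phi$ is at
bounded distance from $f\mapsto hfh^{-1}$.
\end{theorem}

Every infinite-type surface with finite genus and countably many ends has
a signature. Indeed, it is the surface $S(g,n,\xi)$ of genus $g$ with end
space $\omega^\xi\cdot n+1$, for some countable ordinal $\xi\geq1$. If
$n\geq2$ and $\xi$ is a successor, its mapping class group is boundedly
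generated \cite{mannrafi}, and coarse equivalences between such groups are
the same as quasi-isometries. Theorem~\ref{thm:main} therefore gives:

\begin{corollary}\label{cor:countable}
For non-exceptional signatures, the mapping class groups of $S(g,n,\xi)$
and $S(g',n',\xi')$ are coarsely equivalent if and only if
$(g,n,\xi)=(g',n',\xi')$. In particular, in each finite genus there are
uncountably many quasi-isometry types of boundedly generated mapping class
groups.
\end{corollary}

We also obtain rigidity among all Polish groups. Let $\Map^\pm(S)$ denote
the extended mapping class group.

\begin{corollary}\label{cor:groups}
Let $S$ have non-exceptional signature.
\begin{enumerate}
\item The group of coarse equivalences of $\Map(S)$, modulo bounded
distance, is $\Map^\pm(S)$.
\item Every Polish group coarsely equivalent to $\Map(S)$ admits a
continuous homomorphism to $\Map^\pm(S)$ which is a coarse equivalence.
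\end{enumerate}
\end{corollary}

The quasi-isometric classification of infinite-type mapping class groups
arises from the work of Mann--Rafi \cite{mannrafi}; see
\cite[Problem~2.46(b)]{k3} and the discussion in \cite{dhl}. Earlier work
concerns invariants such as hyperbolicity \cite{anschel,bnv}, coarse rank
and divergence \cite{shift,bnqr}, and asymptotic dimension \cite{shift,ks}.
Coarse rank and asymptotic dimension are infinite for all of the boundedly
generated groups in Corollary~\ref{cor:countable}. The closest
classification result is due to Domat--Hoganson--Lyman \cite{dhl}, who show
that the homeomorphism groups of the end spaces $\omega^\xi\cdot n+1$ fall
into only three coarse equivalence classes. Theorem~\ref{thm:main} is an
infinite-type counterpart of the rigidity theorems of
Behrstock--Kleiner--Minsky--Mosher \cite{bkmm} and Hamenst\"adt \cite{ham},
and it uses the finite-type theorem as an input. We do not treat infinite
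genus, the exceptional signatures, or surfaces whose maximal ends are
infinite in number or of several types.

\subsection{Outline}

The group $\Map(S)$ contains many copies, which we call \textit{sheets},
of the mapping class group of the $n$-punctured surface of genus $g$. We
recognize them by a linking property. Arbitrarily far from a sheet there is
a sequence of $(n-1)$-spheres of bounded size which have no fillings of
bounded size that stay away from the sheet. Conversely, every locally finite
subset with this property coarsely contains a sheet.

Section~\ref{sec:prelim} collects the results that we quote, and
Section~\ref{sec:model} describes a Kopreski--Shaji model \cite{ks} suited
to our surfaces. In Section~\ref{sec:fill} we show that spheres of bounded
size in the model have fillings of bounded size, with control of
intersection numbers. Section~\ref{sec:link} proves the linking property
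and its converse, and Section~\ref{sec:rigid} deduces
Theorem~\ref{thm:main} and Corollary~\ref{cor:groups}.

Several ideas come from earlier work. The spheres in Section~\ref{sec:link}
are modelled on the loops with which Webb \cite{webb} shows that arc
complexes satisfy no combinatorial isoperimetric inequality. We detect them
by distinguishing bounded from unbounded subsurface projections along an
ultrafilter, as with the jets of \cite{bkmm}. The surgery in
Section~\ref{sec:fill} adapts the dismantling arguments of
Przytycki--Schultens \cite{ps} and Hensel--Osajda--Przytycki \cite{hop}.
Inserting a puncture by means of geodesic representatives follows
Leininger--Mj--Schleimer \cite{lms}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Coarse structure}

A \textit{gauge} is a non-decreasing function $\N\to\N$, where $0\in\N$. A
map $\Phi$ between integer-valued metric spaces is
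\textit{$\eta$-controlled}, for a gauge $\eta$, if
$d(\Phi x,\Phi y)\leq\eta(d(x,y))$. It is an \textit{$\eta$-coarse
equivalence} if in addition there is an $\eta$-controlled map $\Psi$ such
that $\Phi\Psi$ and $\Psi\Phi$ move points by at most $\eta(0)$. A subset is
\textit{locally finite} if it meets every ball in a finite set.

A subset $A$ of a Polish group is coarsely bounded if and only if, for every
identity neighborhood $U$, we have $A\subset(FU)^k$ for some finite set $F$
and some $k$ \cite[Prop.~2.15]{rosendal}. We use the following model for the
coarse structure.

\begin{proposition}[{\cite[Prop.~4.3, Lem.~4.4]{ks}}]\label{prop:ks}
Let $V$ be a coarsely bounded open subgroup of a Polish group $G$, and let
$z_1,z_2,\dots$ generate $G$ over $V$. For all $f\in G$ and all $i$, join
$fV$ to $fz_iV$ by an edge of length $i$. With the resulting metric on
$G/V$, the orbit map $G\to G/V$ is a coarse equivalence.
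\end{proposition}

\subsection{Ends}\label{sec:ends}

Let $S$ have finite genus $g$ and end space $E$, so that $\Sigma=S\cup E$ is
a closed surface of genus $g$. Following \cite{mannrafi}, write
$x\preccurlyeq y$ if every neighborhood of $y$ in $E$ contains a clopen copy
of a neighborhood of $x$. Two ends have the same \textit{type} if they are
equivalent in this preorder, and every end lies below a maximal one. A
clopen neighborhood $U$ of $x$ is \textit{stable} if every smaller clopen
neighborhood of $x$ is homeomorphic to $U$, and $S$ is \textit{stable} if
every end has a stable neighborhood. Stable neighborhoods of ends of the same
type are homeomorphic \cite[Lem.~4.17]{mannrafi}.

From now on $S$ has non-exceptional signature $(g,n)$. We write
$P=\{p_1,\dots,p_n\}$ for the set of maximal ends,
$\Sigma^\circ=\Sigma\setminus P$, and $G=\Map^\pm(S)$.

\begin{lemma}\label{lem:ends}
\leavevmode
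\begin{enumerate}
\item The clopen subsets of $E$ containing exactly one point of $P$ are all
homeomorphic, and each contains an isolated end outside $P$.
\item For every compact open $X_0\subset E\setminus P$ there is a compact
open $B\subset E\setminus P$ such that the spaces $X\sqcup B$, for $X$ clopen
in $X_0$, have finitely many homeomorphism types.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be a stable neighborhood of $x$ and let $X\subset U$ be clopen. If
$x\in X$, then $X\cong U$. Otherwise
$X\sqcup U\cong X\sqcup(U\setminus X)=U$.

Take $x\in P$. Any compact open $X\subset E\setminus P$ is a finite disjoint
union of sets with clopen copies in $U\setminus\{x\}$, so $X\sqcup U\cong U$.
This proves the first assertion of (1). If $E$ had no isolated points, it
would be a Cantor set and every end would be maximal. If a point of $P$ were
isolated, then $E=P$. Both are excluded, which proves (1).

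For (2), cover $X_0$ by finitely many stable neighborhoods
$U_j\subset E\setminus P$. By (1) there is a compact open copy $B$ of
$\bigsqcup_jU_j$ in $E\setminus P$. By the first paragraph, $X\sqcup B$ is a
disjoint union of one or two copies of each $U_j$.
\end{proof}

It follows that every compact open subset of $E\setminus P$ has a clopen copy
in every neighborhood of every $p_i$, and that filling in an isolated end
does not change the homeomorphism type of $S$. Fix an exhaustion
$X_1\subset X_2\subset\cdots$ of $E\setminus P$ by compact open sets. A
compact open $X\subset E\setminus P$ has \textit{weight at most $k$} if it is
homeomorphic to a clopen subset of $X_k$. The weight of a union of two sets
is bounded in terms of their weights.

\subsection{Annular projections}\label{sec:annular}

For finite sets of curves $x,y$ which both cross a curve $c$, let $d_c(x,y)$
be the diameter of the union of their projections to the annular complex of
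$c$. We use the following standard facts \cite[\S2]{mm}. For two curves
$x,y$, the number $d_c(x,y)$ is bounded in terms of $i(x,y)$. The power
$T_c^k$ of the Dehn twist moves projections by $|k|$, up to a uniform error.
A multitwist about curves disjoint and distinct from $c$ moves projections a
uniformly bounded amount.

\subsection{Known rigidity theorems}

\begin{theorem}[{\cite[Thm.~1.1]{bkmm}, \cite{bm}}]\label{thm:bkmm}
Let $N$ be the $n$-punctured surface of genus $g$, where $3g-3+n\geq2$ and
$(g,n)\neq(1,2)$. Every quasi-isometry of $\Map^\pm(N)$ is within distance
$C$ of a left multiplication, where $C$ depends only on $N$ and the
quasi-isometry constants. The largest dimension of a quasi-flat in
$\Map^\pm(N)$ is $3g-3+n$.
\end{theorem}

\begin{theorem}[{\cite[Thm.~1.1]{bdr}}]\label{thm:bdr}
For infinite-type surfaces $S$ and $S'$, every isomorphism
$\PMap(S)\to\PMap(S')$ is induced by a homeomorphism.
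\end{theorem}

\subsection{Posets and carriers}

We identify a poset with its order complex, and write $\sd Z$ for the poset
of simplices of a complex $Z$. Maps are made simplicial by subdividing,
relative to any subcomplex where they are already simplicial. We use two
standard tools \cite[\S10]{bjorner}. By \textit{Quillen's fiber lemma}, a
poset map is a homotopy equivalence if the preimage of every set
$\{y':y'\geq y\}$ is contractible. For the \textit{carrier lemma}, assign to
each simplex $\sigma$ of $Z$ a subcomplex $C(\sigma)$ of a target complex,
increasing with $\sigma$. If each $C(\sigma)$ is $(\dim\sigma-1)$-connected,
then there is a map sending every $\sigma$ into $C(\sigma)$. If each
$C(\sigma)$ is contractible, then any two such maps are homotopic.

\section{A curve model and its sheets}\label{sec:model}

\subsection{Cores and markings}

The \textit{faces} of a compact subsurface or graph in $S$ are the components
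of its complement in $\Sigma$. A \textit{core} is a compact subsurface of $S$
with $n$ faces, each an open disk containing one point of $P$. We consider
cores up to isotopy in $S$. The inclusion of a core into $\Sigma^\circ$ is a
homotopy equivalence. By Lemma~\ref{lem:ends} and the classification of
surfaces \cite{richards}, every homeomorphism between cores extends to $S$.
Let $\cN=\cN(S)$ be the set of isotopy classes of curves which are essential
and non-peripheral in some core.

For each signature, fix an ordered pair of curves filling the $n$-punctured
surface of genus $g$. A \textit{marking} is the isotopy class of the image of
this pair under a homeomorphism onto the interior of a core. A marking
determines its core, and the set $\M=\M(S)$ of markings is one $G$-orbit. The
\textit{sheet} $F_K\subset\M$ is the set of markings with core $K$.

The stabilizer of a marking is open. It contains with finite index the product
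of the $n$ groups supported in the faces of the core. For any compact
$C\subset S$ there is a core with a face disjoint from $C$, so each of these
$n$ groups is conjugate into the pointwise stabilizer of $C$. Hence the
stabilizer is coarsely bounded. We give $\M$ the $G$-invariant metric $d$ of
Proposition~\ref{prop:ks}, so that $\M$ is coarsely equivalent to $G$ and to
$\Map(S)$.

We count the edges of a graph after erasing its bivalent vertices. A graph in
$S$ \textit{carries} a marking \textit{with length $\ell$} if both curves are
homotopic in $S$ to closed edge paths of length at most $\ell$. The
intersection number of two such markings is bounded in terms of $\ell$ and
the number of edges. A \textit{spine} is a graph without leaves whose regular
neighborhood is a core. There are finitely many $G$-orbits of spines, so we
may fix $\ell_0$ such that every spine $\Gamma$ carries a marking with length
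$\ell_0$. We write $[\Gamma]$ for any such marking. The choices form a finite
set of uniformly bounded diameter.

\begin{definition}
Two markings are \textit{$k$-close} if their intersection number is at most
$k$ and their cores are isotopic in $S\cup X$ for some $X$ of weight at most
$k$.
\end{definition}

\begin{lemma}\label{lem:close}
\leavevmode
\begin{enumerate}
\item For every $r$ there is $k$ such that markings at distance at most $r$
are joined by a chain of at most $r$ steps between $k$-close markings.
\item The distance between $k$-close markings is bounded in terms of $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Only finitely many orbits of edges have length at most $r$, so it is
enough that any two markings are $k$-close for some $k$. Choose small disks
about the points of $P$, with boundaries in $S$, which miss both cores. Let
$X$ be the set of ends outside these disks. In $S\cup X$, both cores are
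isotopic to the complement of the disks.

(2) Say that spines $\Gamma,\Gamma'$ differ by a \textit{slide across $X$} if
$\Gamma'$ is obtained by pushing a subarc of an edge of $\Gamma$ over a disk
whose set of ends is $X\subset E\setminus P$. For each homeomorphism type of
$X$ there are finitely many $G$-orbits of such pairs. Suppose $X$ has weight
at most $k$, and let $B$ be given by Lemma~\ref{lem:ends}(2) for $X_k$. The
face beyond the disk contains a copy of $B$. Sliding $\Gamma'$ onward across
this copy gives a spine $\Gamma''$ that differs from $\Gamma$ by a slide
across $X\sqcup B$. The pairs $(\Gamma,\Gamma'')$ and $(\Gamma',\Gamma'')$
lie in finitely many orbits, so $d([\Gamma],[\Gamma'])$ is bounded in terms
of $k$.

Now let $\mu,\nu$ be $k$-close by means of $X$, and put their curves in
minimal position. Let $W$ be the union of a regular neighborhood of
$\mu\cup\nu$ with those faces all of whose ends lie in $X$. There are finitely
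many topological types of $(W,\mu,\nu)$. The surface $W$ contains both cores
and is $\pi_1$-injective in $S\cup X$, so the cores are isotopic in $W$.
Choose an isotopy in $W$ from a spine of one core to a spine of the other,
depending only on the topological type. Shrinking the added faces to points
and making the isotopy generic, we express it as finitely many slides, each
across a subset of $X$. The previous paragraph now bounds $d(\mu,\nu)$.
\end{proof}

\begin{lemma}\label{lem:sheets}
Let $K$ be a core.
\begin{enumerate}
\item Every marking crosses every $c\in\cN$, and $d_c(\mu,\nu)$ is bounded in
terms of $d(\mu,\nu)$.
\item A bounded subset of $\M$ represents finitely many isotopy classes in
$\Sigma^\circ$. The sheet $F_K$ is locally finite, and the orbit map
$\Map^\pm(\Sigma^\circ)\to F_K$ is a coarse equivalence.
\item If $F_{K'}$ lies in a bounded neighborhood of $F_K$, then $K'=K$.
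\item For every $R$ there is a finite set $B\subset F_K$ such that any
$f\in G$ moving each point of $B$ by at most $R$ satisfies $fK=K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Markings fill $\Sigma^\circ$, and only finitely many curves in $\Sigma^\circ$
have bounded intersection with a given filling pair. Together with
Lemma~\ref{lem:close}(1), this proves (1) and the first assertion of (2).
Distinct points of $F_K$ are distinct in $\Sigma^\circ$, so $F_K$ is locally
finite. The group $\Map^\pm(\Sigma^\circ)$ acts on it transitively, by
isometries, with finite stabilizers. This proves (2).

(3) Let $c$ be a non-peripheral curve in $K'$. Then $F_{K'}$ has unbounded
projection to $c$, and hence so does $F_K$. Every marking in $F_K$ is disjoint
from $\partial K$, so $c$ does not cross $\partial K$. It follows that
$c\subset K$. Thus $K'\subset K$, and so $K'=K$.

(4) Let $\mu=(a,b)\in F_K$ and $B=\{\mu,T_a^N\mu,T_b^N\mu\}$. For $c\in\cN$
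other than $a$, the number $d_c(\mu,T_a^N\mu)$ is bounded independently of
$c$ and $N$: either $c$ is disjoint from $a$, or it crosses $a$, which belongs
to both markings. On the other hand,
$d_{f^{-1}a}(\mu,T_a^N\mu)=d_a(f\mu,fT_a^N\mu)$ is at least $N$ minus a
constant depending on $R$. For large $N$ we conclude that $fa=a$, and
likewise that $fb=b$.
\end{proof}

\subsection{Forgetting and inserting a puncture}

Let $q$ be an isolated end and let $S^+=S\cup\{q\}$. We transport the metric
$d$ to $\M(S^+)$ by any homeomorphism $S\cong S^+$. Inclusion gives a map
$\pi:\M(S)\to\M(S^+)$.

Choose a complete hyperbolic metric on $S^+$ for which $q$ lies on no closed
geodesic. For $\mu\in\M(S^+)$, choose a spine $\Gamma_\mu$ in the union of its
two geodesics. Let $\gamma$ be a path in $S^+$ from $q$ to a point $y$ on no
closed geodesic. Dragging $y$ back along $\gamma$ identifies
$S^+\setminus\{y\}$ with $S$ and makes $\Gamma_\mu$ a spine in $S$. We define
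$\iota_\gamma(\mu)=[\Gamma_\mu]\in\M(S)$, and write $\iota_q$ when $\gamma$ is
constant.

\begin{lemma}\label{lem:insert}
There is a gauge $\eta_0$, independent of $q$, $\gamma$ and the hyperbolic
metric, such that $\pi$ and $\iota_\gamma$ are $\eta_0$-controlled and the
following pairs are at distance at most $\eta_0(0)$:
\begin{enumerate}
\item $\pi\iota_\gamma\mu$ and $\mu$;
\item $\iota_\gamma\mu$ and $\iota_{\gamma'}\mu$, if $\gamma'$ extends $\gamma$
by a path that misses $\Gamma_\mu$ or crosses it once, inside an edge;
\item $\iota_q\pi\nu$ and $\nu$, if the geodesics of $\pi\nu$ are isotopic in
$S$ to $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:close} it suffices to check control on $k$-close pairs.
These remain $k$-close under $\pi$. If $\mu,\nu$ are $k$-close in $S^+$ by
means of $X$, then $\Gamma_\mu$ and $\Gamma_\nu$ lie in a graph with boundedly
many edges, and their cores in $S^+\setminus\{y\}$ become isotopic after
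filling in $X\cup\{y\}$. So their images under $\iota_\gamma$ are $k'$-close,
with $k'$ depending only on $k$. The pairs in (1)--(3) lie in finitely many
orbits.
\end{proof}

\subsection{Sequences}

Fix a non-principal ultrafilter on the indices $m\in\N$. We identify sequences
that agree for almost all $m$. Statements and constructions involving
sequences are understood termwise, for almost all $m$, and a numerical
sequence is \textit{bounded} if it is at most some constant for almost all
$m$. Data with finitely many possible values are then independent of $m$.

Let $\M^*$ be the set of sequences of markings at bounded distance from a fixed
marking. The metric $d$ extends to an integer-valued metric on $\M^*$, and
$\M\subset\M^*$ as the constant sequences. A bounded sequence in a locally
finite set $F\subset\M$ is constant. Thus $d(\mu,F)=d(\mu_m,F)$ for almost all
$m$, whenever $\mu=(\mu_m)\in\M^*$.

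\section{Bounded fillings}\label{sec:fill}

Two points of $\M^*$ are at finite distance, but they need not have bounded
intersection number. Let $\I$ be the flag complex on $\M^*$ in which two
vertices are adjacent if their intersection number is bounded.

\begin{theorem}\label{thm:fill}
The complex $\I$ is contractible.
\end{theorem}

\subsection{Reduction to two isotopy classes}

Fix a marking $\mu_0=(a,b)$ with core $K$, and let $Z\subset\I$ be a finite
subcomplex. We must contract $Z$ in $\I$. By Lemma~\ref{lem:close}(1), each
vertex of $Z$ is joined to $\mu_0$ by a chain of $k$-close markings, with $k$
and the number of steps bounded. Let $X=(X(m))_m$ be the union of the sets of
ends used in these steps. It has bounded weight, and in $Y=S\cup X$ the cores
of all markings in the chains are isotopic to $K$.

For a vertex $\mu$ of $Z$, let $\mu'$ be the marking with the same core that is
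isotopic to $\mu_0$ in $Y$. By Lemma~\ref{lem:sheets}(2), the orbit of the pair
$(\mu,\mu')$ is independent of $m$, so the curves of $\mu$ carry $\mu'$ with
bounded length. The points of $\M^*$ carried with bounded length by the curves
of a simplex of $Z$ are pairwise adjacent. Hence replacing each $\mu$ by $\mu'$
is a homotopy in $\I$. After adding one step to each chain, we may assume that
all vertices of $Z$ are isotopic to $(a,b)$ in $Y$.

For the rest of the proof we work with embedded curves in $S$ rather than with
isotopy classes. We represent the markings in the chains by geodesics in a
fixed hyperbolic metric on $S$. All curves and maps are piecewise linear, in a
structure on $Y$ for which these finitely many geodesics are.

For $c\in\{a,b\}$, let $\mathcal T_c$ be the tree dual to the lifts of $c$ in
the universal cover $\tilde Y$. Fix a collar of $c$ in $S$. Let
$f_c:\tilde Y\to\mathcal T_c$ be an equivariant map that collapses each lift of
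the collar onto the corresponding edge and sends all other points to vertices.
The \textit{$c$-span} of a path is the diameter of the $f_c$-image of a lift.
The $c$-span of a closed curve is the largest $c$-span of a path going once
around it.

If $1\neq t\in\pi_1Y$ has a fixed point in $\mathcal T_c$, then $\Fix(t)$ is a
single closed edge when $t$ is conjugate to a power of $c$, and a single vertex
otherwise. For $x\in\tilde Y$ we then have
\begin{equation}\label{eq:elliptic}
d\bigl(f_c(x),\Fix(t)\bigr)=\tfrac12\,d\bigl(f_c(x),f_c(tx)\bigr).
\end{equation}

\begin{lemma}\label{lem:span}
The curves of the markings in the chains have bounded $a$-span and bounded
$b$-span.
\end{lemma}

\begin{proof}
This holds for $\mu_0$. Suppose it holds for $\mu$. A curve of the next marking
either belongs to $\mu$ or is cut by $\mu$ into boundedly many arcs. So it is
enough to bound $\diam f_c(\Omega)$, where $\Omega\subset\tilde Y$ is a lift of
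a component of $Y\setminus\mu$.

If this component is a disk, then $\partial\Omega$ consists of boundedly many
arcs of $\mu$. Otherwise the component is isotopic to a component of
$Y\setminus K$, and the stabilizer of $\Omega$ fixes a vertex $v$ of
$\mathcal T_c$. Each boundary line of $\Omega$ is then invariant under an
element that fixes only $v$, with a fundamental segment of bounded $c$-span. By
\eqref{eq:elliptic}, its image is boundedly close to $v$. In both cases
$f_c(\partial\Omega)$ lies in a ball of bounded radius.

If $f_c(\Omega)$ left the $2$-neighborhood of this ball, some closed half-plane
bounded by a lift of $c$ would meet $\Omega$ and miss $\partial\Omega$. It would
lie in $\Omega$, and so $c$ would be disjoint from $\mu$. This is impossible,
since $\mu$ fills $\Sigma^\circ$.
\end{proof}

\subsection{Complexes of isotopic curves}

An \textit{$a$-curve} is a sequence of curves in $S$, isotopic to $a$ in $Y$,
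with bounded $a$-span and bounded $b$-span. A \textit{$b$-curve} is a sequence
of curves in $S$, isotopic to $b$ in $Y$, with bounded $b$-span. (We do not
require a $b$-curve to have bounded $a$-span.) Two such curves are
\textit{compatible} if they are equal or meet in boundedly many points.

Let $\tau$ be a finite, possibly empty, set of pairwise compatible curves, and
let $c\in\{a,b\}$. Let $\cL_c(\tau)$ be the flag complex on the $c$-curves
compatible with every member of $\tau$, with edges given by compatibility. Let
$\cD_c(\tau)$ be the flag complex on the same vertices, with edges given by
disjointness.

\begin{lemma}\label{lem:dismantle}
If $\cD_c(\tau)$ is non-empty, then it is contractible.
\end{lemma}

\begin{proof}
Consider a finite subcomplex, with vertex set $V$. Take a generic parallel copy
of some vertex to obtain a vertex $\beta\notin V\cup\tau$ transverse to every
member of $V$. We will homotope the subcomplex into the star of $\beta$.

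Orient $c$. The lifts $\tilde\alpha_e$ of a $c$-curve $\alpha$ are indexed by the
edges $e$ of $\mathcal T_c$, and they separate one another as the edges do. Let
$L_e(\alpha)$ be the open half-plane to the left of $\tilde\alpha_e$. Unless
every member of $V$ is disjoint from $\beta$, let $D$ be the largest distance
between midpoints of edges $e,e'$ such that $\tilde\alpha_e$ meets
$\tilde\beta_{e'}$ for some $\alpha\in V$. By \eqref{eq:elliptic}, $D$ is
bounded. Call $\alpha$ \textit{right-extremal} if it realizes $D$ with $e'$ to
the right of $e$, or with $e'=e$ when $D=0$. Define \textit{left-extremal}
symmetrically.

Suppose there are right-extremal curves in $V$. Fix $e$, and choose such a curve
$\alpha$ with $L_e(\alpha)$ minimal under inclusion. Consider the components $J$
of the sets $\tilde\beta_{e'}\cap L_e(\alpha)$, where $e'$ is at distance $D$ to
the right of $e$ (or $e'=e$ if $D=0$). Each is an arc with both endpoints on
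$\tilde\alpha_e$.

We claim that $J$ meets no lift of $\alpha$, and no lift of any $\alpha'\in V$
disjoint from $\alpha$. Such a lift would miss $\tilde\alpha_e$ and hence lie in
$L_e(\alpha)$. Its index $e''$ would therefore be to the left of $e$ or equal to
$e$. In the first case $d(e'',e')>D$, contradicting the choice of $D$. In the
second, $\alpha'$ is right-extremal and $L_e(\alpha')\subsetneq L_e(\alpha)$,
contradicting the choice of $\alpha$.

By the claim, arcs $J$ in different orbits of the stabilizer of $e$ project to
different components of $\beta\setminus\alpha$. In the annular cover associated
with $e$ they give finitely many disjoint arcs, each cutting a disk off the left
side of the closed lift of $\alpha$. For each maximal such disk, replace its side
on $\alpha$ by its side on $\beta$. The result projects to an embedded curve in
$S$ which is homotopic to $\alpha$ in $Y$. Push it slightly to its left to obtain
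$\alpha^*$.

The curve $\alpha^*$ is obtained by replacing disjoint subarcs of $\alpha$ with
homotopic subarcs of $\beta$. Hence each of its spans is bounded in terms of the
corresponding spans of $\alpha$ and $\beta$. It follows each subarc of $\alpha$
or $\beta$ at most once, and it is disjoint from $\alpha$, so it is compatible
with $\tau$. Thus $\alpha^*$ is a vertex of $\cD_c(\tau)$. By the claim it is
disjoint from every $\alpha'\in V$ that is disjoint from $\alpha$, so replacing
$\alpha$ by $\alpha^*$ is a homotopy.

Finally, $\tilde\alpha^*_e$ meets $\tilde\beta_{e'}$ only if $\tilde\alpha_e$
does, and it misses all the lifts of $\beta$ used above. So $\alpha^*$ is not
right-extremal for $D$, and it is left-extremal only if $\alpha$ was. Repeating
this step and its mirror image removes all extremal curves, which lowers $D$.
After finitely many steps every vertex is disjoint from $\beta$.
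\end{proof}

\begin{lemma}\label{lem:L}
If $\cL_c(\tau)$ is non-empty, then it is contractible.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:dismantle} and the carrier lemma, there is a map
$\sd\cL_c(\tau)\to\cD_c(\tau)$ that sends each chain
$\sigma_0\subset\dots\subset\sigma_j$ into $\cD_c(\tau\cup\sigma_0)$. Both this
map and the identity send the chain into $\cL_c(\tau\cup\sigma_0)$, which is a
cone. So the identity is homotopic to a map into the contractible complex
$\cD_c(\tau)$.
\end{proof}

\begin{lemma}\label{lem:nonempty}
If $\tau$ consists of $a$-curves, then $\cL_b(\tau)$ is non-empty.
\end{lemma}

\begin{proof}
Cut $\bigcup\tau$ into boundedly many arcs that meet only at endpoints. They have
bounded $b$-span. Surround their interiors by thin bigons in $S$ that also meet
only at endpoints. On each lifted bigon $\Delta$, redefine $f_b$ equivariantly,
keeping its boundary values and keeping its image in the subtree $f_b(\Delta)$,
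so that the arc maps to a geodesic at constant speed. The new map $f'$ is at
bounded distance from $f_b$.

Let $s$ be a generic point of an edge $e$ of $\mathcal T_b$. The preimage under
$f'$ of the orbit of $s$ projects to a compact $1$-manifold in $Y$. It lies in the
union of the collar and the bigons, hence in $S$, and it meets $\bigcup\tau$ in
boundedly many points. In the annular cover associated with $e$, the maps $f_b$
and $f'$ take values on the same side of $s$ outside a compact set. So
$f'^{-1}(s)$ separates the two ends of this cover and has an essential component.
Its projection is isotopic to $b$ in $Y$. It has bounded $b$-span because $f'$ is
constant on its lift.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fill}]
Let $\mathcal A$ be the poset of pairs $(\tau,\delta)$, where $\tau$ is a simplex
of $\cL_a(\varnothing)$ and $\delta$ is a simplex of $\cL_b(\tau)$. The pairs
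$(\tau',\delta)$ with $\tau'\supset\tau$ deformation retract onto
$\sd\cL_b(\tau)$, by $(\tau',\delta)\mapsto(\tau,\delta)$. By
Lemmas~\ref{lem:L} and~\ref{lem:nonempty} and Quillen's fiber lemma, $\mathcal A$
is contractible.

The curves of a pair $(\tau,\delta)$ form a connected graph with boundedly many
edges. Let $W$ be its regular neighborhood together with the complementary
components that are disks in $Y$. Then $W$ is $\pi_1$-injective in $Y$ and
contains curves isotopic to $a$ and $b$, so it contains an isotopic copy of $K$.
Shrink this copy to a neighborhood of a spine and move it off the added disks. It
is then a core in $S$, with a marking $\mu(\tau,\delta)$ isotopic to $\mu_0$ in
$Y$. These choices can be made to depend only on the topological type of
$(W,\tau,\delta)$, so the graph carries $\mu(\tau,\delta)$ with bounded length.

Comparable pairs therefore give markings with bounded intersection number. Since
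$X$ has bounded weight, these markings are at bounded distance by
Lemma~\ref{lem:close}(2). As $\mathcal A$ is connected and contains
$(\{a\},\{b\})$, we obtain a simplicial map $\mathcal A\to\I$. By
Lemma~\ref{lem:span}, sending a simplex of $Z$ to its curves defines a map
$\sd Z\to\mathcal A$. The composite $\sd Z\to\I$ assigns to each simplex a marking
carried with bounded length by its curves, so it is homotopic to the inclusion.
Hence $Z$ is null-homotopic in $\I$.
\end{proof}

\subsection{Straightening}

We will use the following uniform consequence. The diameter of a simplex, or of
its image under a simplicial map, always means the $d$-diameter of the set of
vertices.

\begin{corollary}\label{cor:straighten}
For every $k_0$ there is a gauge $\rho$ with the following property. Let $Z$ be a
finite complex of dimension at most $n$, and let $s$ map its vertices to $\M^*$.
Then $s$ extends to a simplicial map $s'$ from a subdivision of $Z$ to $\I$, with
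\[\diam s'(\sigma)\leq\rho(\diam s(\sigma))\]
for every simplex $\sigma$ of $Z$. Simplices on which all intersection numbers of
$s$ are at most $k_0$ need not be subdivided.
\end{corollary}

\begin{proof}
Say that a map from the vertices of a complex to $\M$ has \textit{size at most
$r$} if the number of vertices, the diameter of the image, and the intersection
numbers along edges are all at most $r$. We claim that for every $r$ there is $r'$
such that a piecewise linear sphere of size at most $r$ bounds a ball of size at
most $r'$. Otherwise there are spheres of size at most $r$ with no filling of size
at most $m$, for each $m$. Translate them by $G$ so that they contain $\mu_0$. They
then define a sphere in $\I$. A filling of it, which exists by
Theorem~\ref{thm:fill}, gives fillings of bounded size for almost all $m$, a
contradiction.

Now apply the claim termwise to the simplices of $Z$, in order of dimension,
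leaving alone those with intersection numbers at most $k_0$. By induction, the size
of $s'$ on $\sigma$ is bounded in terms of $k_0$ and $\diam s(\sigma)$.
\end{proof}

\section{A coarse characterization of sheets}\label{sec:link}

The following complexes play the role of the complement of a subset of $\M$.

\begin{definition}
Let $F\subset\M$ be non-empty and locally finite, and let $\theta$ be a gauge. The
simplices of $\W_\theta(F)$ are the finite sets $\sigma\subset\M^*$ with
$d(\sigma,F)\geq\theta(\diam\sigma)$.
\end{definition}

Larger gauges give smaller complexes. We prove two complementary statements.

\begin{proposition}\label{prop:link}
There is a gauge $\theta_*$ such that, for every core $K$ and every gauge
$\theta\geq\theta_*$, some $(n-1)$-sphere in $\W_\theta(F_K)$ is not null-homotopic
in $\W_{\theta_*}(F_K)$.
\end{proposition}

\begin{proposition}\label{prop:unlink}
For every gauge $\theta$ there are a gauge $\theta'\geq\theta$ and a constant $R$
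with the following property. Let $F\subset\M$ be non-empty and locally finite, and
suppose that for some $1\leq k\leq n-1$ a $k$-sphere in $\W_{\theta'}(F)$ is not
null-homotopic in $\W_\theta(F)$. Then $k=n-1$, and the $R$-neighborhood of $F$
contains a sheet.
\end{proposition}

\subsection{Spheres that link a sheet}

\begin{proof}[Proof of Proposition~\ref{prop:link}]
Since $G$ is transitive on cores, we may fix $K$. Let $\partial_i$ be the boundary
of the face containing $p_i$, and choose an isolated end $q_i$ in that face. Let
$\Gamma$ be a spine of $K$ and let $a\subset K$ be a non-peripheral curve. Choose
pairwise disjoint embedded rays $\gamma_i$, transverse to $\Gamma$, such that
$\gamma_i$ starts at $q_i$, crosses $\partial K$ once, and spirals onto $a$.

For $t\in\N^n$, move each $q_i$ along $\gamma_i$ until it has crossed $\Gamma$
exactly $t_i$ times. Then drag it back, taking $\Gamma$ along. Let $\Gamma(t)$ be
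the resulting spine and put $\mu(t)=[\Gamma(t)]$. These markings have three
properties.
\begin{enumerate}
\item If $t_i=0$, then $\mu(t)$ is disjoint from $\partial_i$.
\item There is $k_0$ that bounds the distance and the intersection number of
$\mu(t)$ and $\mu(t')$ whenever $\|t-t'\|_\infty\leq1$.
\item $d(\mu(t),F_K)\to\infty$ as $\|t\|_\infty\to\infty$.
\end{enumerate}
Property (1) is immediate. In (2), the spines differ by slides across at most $n$
punctures along disjoint arcs, so the pairs lie in finitely many orbits.

For (3), suppose $d(\mu(t),\nu)\leq r$ with $\nu\in F_K$. Forgetting all the $q_i$
takes $\Gamma(t)$ to $\Gamma$ and maps $F_K$ bijectively to a sheet. By
Lemma~\ref{lem:insert} and local finiteness, $\nu$ lies in a finite set depending
only on $r$. So $d(\mu(t),\mu(0))$ is bounded in terms of $r$. Now forget only the
$q_j$ with $j\neq i$. Each further turn of $\gamma_i$ then changes $\Gamma(t)$ by
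the point-push $T_{a_+}T_{a_-}^{-1}$, where $a_\pm\in\cN$ are copies of $a$ on the
two sides of $q_i$. Projecting to $a_+$ and using Lemma~\ref{lem:sheets}(1) bounds
$t_i$.

For $x\in\Z^n$, put $|x|=(|x_1|,\dots,|x_n|)$ and define the sequence
\[\mu_x=\Bigl(\,\prod_{i\,:\,x_i>0}T_{\partial_i}^{\,m}\;\mu(|x|)\Bigr)_{m\in\N}.\]
The twists $T_{\partial_i}$ fix $F_K$ pointwise. Hence $\mu_x\in\M^*$ and
$d(\mu_x,F_K)=d(\mu(|x|),F_K)$. If $\|x-x'\|_\infty\leq1$, then by (1) the pair
$(\mu_x,\mu_{x'})$ is a translate of $(\mu(|x|),\mu(|x'|))$, so it satisfies the
bound in (2). Triangulate $Q=\partial[-N,N]^n$ by subdividing its unit cubes without
adding vertices. For large $N$, property (3) shows that $x\mapsto\mu_x$ is a
simplicial map $Q\to\W_\theta(F_K)$.

Let $\rho$ be given by Corollary~\ref{cor:straighten} for $k_0$, and set
$\theta_*=\rho+1$. Suppose our sphere bounds a ball in $\W_{\theta_*}(F_K)$.
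Straightening it gives a ball in $\I$ with the same boundary and with no vertex in
$F_K$.

Fix a curve $z_i$ crossing $\partial_i$. For $\mu\in\M^*$, set $u_i(\mu)=0$ if $\mu$
is disjoint from $\partial_i$. Otherwise set $u_i(\mu)=-1$ if
$d_{\partial_i}(\mu,z_i)$ is bounded, and $u_i(\mu)=1$ if it is not. On a simplex of
$\I$, the function $u_i$ does not take both values $\pm1$. Moreover,
$u=(u_1,\dots,u_n)$ vanishes only on $F_K$. So the affine extension of $u$ maps our
ball into $\R^n\setminus\{0\}$. On the other hand, $u_i(\mu_x)$ is either $0$ or the
sign of $x_i$. Hence the straight-line homotopy from $u|_Q$ to the inclusion of $Q$
avoids $0$. The inclusion is essential in $\R^n\setminus\{0\}$, a contradiction.
\end{proof}

\subsection{Pushing away from a locally finite set}

Fix a non-empty locally finite set $F\subset\M$, and represent markings by geodesics
in a fixed hyperbolic metric on $S$. A \textit{bounded graph} is a sequence $H$ of
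connected embedded graphs in $S$, with boundedly many edges, that contains the curves
of some point of $\M^*$. Let $\W_\theta(F;H)$ be the full subcomplex of
$\W_\theta(F)$ on the vertices carried by $H$ with bounded length.

A \textit{deep disk} is a sequence of closed disk neighborhoods of some $p_i$ in
$\Sigma$, with boundaries in $S$, which shrink to $p_i$. The points of $F$ are
constant sequences, so each of them misses every deep disk. A puncture in a deep disk
can therefore be used to move away from all of $F$ at once.

\begin{lemma}\label{lem:push}
For every gauge $\theta$ there is a gauge $\hat\theta\geq\theta$, independent of $F$,
with the following property. Let $D'\subset\inter D$ be deep disks such that
$D\setminus D'$ contains exactly one end $q$. Let $H$ be a bounded graph having
$\inter D$ as a face, and obtain $H'$ by adding $\partial D'$ and an arc in $D$ from
$\partial D$ to $\partial D'$. Then $\W_\theta(F;H')$ is non-empty, and every finite
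subcomplex of $\W_{\hat\theta}(F;H)$ is null-homotopic in it.
\end{lemma}

\begin{proof}
Let $V\subset\M^*$ be a finite non-empty set carried by $H$ with bounded length. Let
$W\subset S$ consist of a regular neighborhood of $H$ and the faces with at most one
end. The topological type of $(W,H)$ and the classes of the curves of $V$ in $W$ are
independent of $m$. Choose complete hyperbolic metrics on $S^+=S\cup\{q\}$ that
restrict to one fixed metric with geodesic boundary on $W$. We use these metrics in
Lemma~\ref{lem:insert}. The spines $\Gamma_{\pi\mu}\subset W$, for $\mu\in V$, may
then be chosen independently of $m$.

Each point of $V\cup F$ lies, up to isotopy, outside the face of $W$ that contains
$q$. This face has geodesic boundary, so Lemma~\ref{lem:insert}(3) applies to all
these points. The controlled map $\iota_q\pi$ thus sends $\iota_\gamma\pi\mu$
uniformly close to $\mu$, for $\mu\in V$, and moves the points of $F$ a uniformly
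bounded amount. Hence there is a gauge $\eta_1$, depending only on $S$, such that for
every path $\gamma$,
\begin{equation}\label{eq:far}
d(\mu,\nu)\leq\eta_1\bigl(d(\iota_\gamma\pi\mu,\nu)\bigr)
\qquad(\mu\in V,\ \nu\in F).
\end{equation}

Let $\lambda$ be a simple loop that runs from $q$ into $W$, once around a curve
parallel to a curve of $V$, and back. We choose it inside $W\cup(D\setminus D')$,
independently of $m$, and transverse to the spines $\Gamma_{\pi\mu}$. Fix $t\in\N$.
Choose initial segments $\gamma_0,\dots,\gamma_N$ of $\lambda^t$, with $\gamma_0$
constant and $\gamma_N=\lambda^t$, such that each step crosses each of these spines
at most once. Here $N$ is independent of $m$, and $H'$ carries every
$\iota_{\gamma_j}\pi\mu$ with bounded length. Consider the maps
\[\mathrm{id},\quad\iota_{\gamma_0}\pi,\quad\iota_{\gamma_1}\pi,\quad\dots,\quad
\iota_{\gamma_N}\pi\;:\;V\to\M^*.\]
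By Lemma~\ref{lem:insert}, after enlarging $\eta_1$, the images of a set of diameter
$r$ under two consecutive maps have union of diameter at most $\eta_1(r)$. Assume
also that $\eta_1(r)\geq r$, and put $\hat\theta=\eta_1\circ\theta\circ\eta_1+1$. If
$\sigma\subset V$ is a simplex of $\W_{\hat\theta}(F)$, then by \eqref{eq:far} this
union is a simplex of $\W_\theta(F;H')$. So the maps define a homotopy in
$\W_\theta(F;H')$.

The final set $\iota_{\lambda^t}\pi V$ has diameter bounded independently of $t$. It
is uniformly close to the image of $V$ under the $t$-th power of a point-push
$T_{c_+}T_{c_-}^{-1}$ with $c_\pm\in\cN$. By Lemma~\ref{lem:sheets}(1), its distance
from $V$ tends to infinity with $t$. If $d(\iota_{\lambda^t}\pi\mu,F)\leq r$, then
\eqref{eq:far} gives $d(\iota_{\lambda^t}\pi\mu,\mu)\leq r+\eta_1(r)$. So its distance
from $F$ tends to infinity as well. For large $t$ it is a single simplex of
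$\W_\theta(F;H')$, which proves both assertions.
\end{proof}

\begin{lemma}\label{lem:escape}
Suppose that the $R$-neighborhood of $F$ contains no sheet. Then every bounded graph
carries, with bounded length, some $\nu\in\M^*$ with $d(\nu,F)>R$.
\end{lemma}

\begin{proof}
Fix $\mu_0\in F_K$. The graph contains a point $(f_m\mu_0)\in\M^*$, where $f_m\in G$.
For each $\mu\in F_K$, it carries $(f_m\mu)\in\M^*$ with bounded length. Suppose that
each of these sequences is within $R$ of a point of $F$. Let $B$ be given by
Lemma~\ref{lem:sheets}(4) for $2R$. For $m,m'$ in some set of the ultrafilter, we have
$d(f_m\mu,f_{m'}\mu)\leq2R$ for all $\mu\in B$. So $K'=f_mK$ is independent of $m$.
Since $F_{K'}$ is locally finite, $f_m\mu_0$ is independent of $m$, and hence so is the
bijection $f_m:F_K\to F_{K'}$. Thus $F_{K'}$ lies in the $R$-neighborhood of $F$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unlink}]
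Put $\theta_{n+1}=\theta$, and use Lemma~\ref{lem:push} to define
$\theta_j=\hat\theta_{j+1}$ for $j=n,\dots,0$. Let $R=\theta_0(0)$ and
$\theta'=\theta_0\circ\rho+\rho$, where $\rho$ is given by
Corollary~\ref{cor:straighten} and $\rho(r)\geq r$. Suppose that $k<n-1$, or that
$k=n-1$ and the $R$-neighborhood of $F$ contains no sheet. We contract an arbitrary
$k$-sphere in $\W_{\theta'}(F)$.

Straightening the sphere is a homotopy in $\W_{\theta_0}(F)$, since the straightened
image of each simplex spans a simplex of that complex. By Theorem~\ref{thm:fill}, the
result extends to a simplicial map $s:Z\to\I$ from a $(k+1)$-ball. For a simplex
$\sigma$ of $Z$, let $H(\sigma)$ be the bounded graph formed by the curves of
$s(\sigma)$. About each $p_i$ choose deep disks
$D_i^0\supset D_i^1\supset\dots\supset D_i^{n+1}$ that miss every $H(\sigma)$, with
exactly one end between consecutive disks.

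Let $\cP$ be the poset, under inclusion, of bounded graphs which for each $i$ either
miss $D_i^0$ or have its interior as a face. Let $\cO\subset\cP$ consist of those for
which the second alternative holds for some $i$. Lemma~\ref{lem:push} applies to the
graphs in $\cO$, so we first move as much of the ball as possible into $\cO$.

\smallskip\noindent
\textit{Step 1: for $H=H(\sigma)$, the poset $\cO_{\geq H}$ is $(n-2)$-connected.}
A graph containing $H$ is determined by its intersections with the faces of $H$, and
these can be chosen independently. So $\cP_{\geq H}$ is a product of posets with least
elements, one for each face. The disks $D_i^0$ lie in $n$ different faces. In the
factor for the $i$-th of these, the graphs containing $\partial D_i^0$ form a non-empty
upward closed subposet $O_i$. The poset $\cO_{\geq H}$ consists of the points with a
coordinate in some $O_i$. As the factors are contractible, it is homotopy equivalent to
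the join $O_1*\dots*O_n$, which is $(n-2)$-connected.

\smallskip\noindent
\textit{Step 2: enlarging the graphs.}
By Step 1 and the carrier lemma, there is a map from the $(n-1)$-skeleton of $\sd Z$ to
$\cO$ that sends each chain $\sigma_0\subset\dots\subset\sigma_j$ into
$\cO_{\geq H(\sigma_0)}$. Subdivide to make it simplicial. If $k=n-1$, cone the boundary
of each $n$-simplex $\sigma_0\subset\dots\subset\sigma_n$ to a new vertex, and send that
vertex to $H(\sigma_0)$. We obtain a subdivision $Z'$ of $Z$ and a simplicial map
$\Lambda:Z'\to\cP$.

For a simplex $\tau$ of $Z'$, let $\Lambda_\tau$ be the largest graph in $\Lambda(\tau)$.
Then $\Lambda_\tau\in\cO$ unless $\tau$ is a cone vertex. Form $\Lambda_\tau^j$ by adding
the circles $\partial D_i^1,\dots,\partial D_i^j$, together with fixed arcs joining each
to the previous one, for every $i$ with $\partial D_i^0\subset\Lambda_\tau$. Set
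\[C_j(\tau)=\W_{\theta_j}(F;\Lambda_\tau^j).\]
These complexes increase with $\tau$ and with $j$. If $\tau$ is not a cone vertex, then by
Lemma~\ref{lem:push} the complex $C_{j+1}(\tau)$ is non-empty, and finite subcomplexes of
$C_j(\tau)$ are null-homotopic in it. If $\tau$ is a cone vertex, then $C_0(\tau)$ is
non-empty by Lemma~\ref{lem:escape}.

\smallskip\noindent
\textit{Step 3: filling the sphere.}
Let $v$ be a vertex of $\partial Z'$, and let $\sigma_0\subset\dots\subset\sigma_j$ be the
smallest simplex of $\sd Z$ containing it. Send $v$ to a vertex of $s(\sigma_0)$. This
marking is contained in $H(\sigma_0)\subset\Lambda(v)$. The resulting map
$\partial Z'\to\W_{\theta_0}(F)$ is the composite of $s$ with a simplicial approximation to
the identity of $\partial Z$. So it is homotopic to our sphere, and it sends each simplex
$\tau$ into $C_0(\tau)$. By Step 2 we can extend it over $Z'$ by induction on dimension,
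sending each $j$-simplex $\tau$ into $C_{j+1}(\tau)$. The extension takes values in
$\W_{\theta_{n+1}}(F)=\W_\theta(F)$.
\end{proof}

\subsection{Coarse equivalences preserve sheets}

\begin{theorem}\label{thm:sheets}
Let $S'$ have non-exceptional signature $(g',n')$ and let $\Phi:\M(S)\to\M(S')$ be an
$\eta$-coarse equivalence. Then $n=n'$, and there is a bijection $K\mapsto K'$ between
cores such that the Hausdorff distance between $\Phi(F_K)$ and $F_{K'}$ is bounded in
terms of $S$, $S'$ and $\eta$.
\end{theorem}

\begin{proof}
Let $\Psi$ be a coarse inverse. Both maps act on sequences, and $F'=\Phi(F_K)$ is locally
finite. Choose $\theta$, depending only on $\eta$ and $\theta_*$, such that $\Psi$ maps
$\W_\theta(F')$ into $\W_{\theta_*}(F_K)$. Let $\theta'$ and $R$ be given by
Proposition~\ref{prop:unlink} for $S'$ and $\theta$. For a large enough gauge $\theta''$,
the map $\Phi$ sends $\W_{\theta''}(F_K)$ into $\W_{\theta'}(F')$, and
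$\sigma\cup\Psi\Phi\sigma$ is a simplex of $\W_{\theta_*}(F_K)$ for each simplex $\sigma$
of $\W_{\theta''}(F_K)$. Hence $\Phi$ takes the sphere of Proposition~\ref{prop:link} to an
$(n-1)$-sphere in $\W_{\theta'}(F')$ that is not null-homotopic in $\W_\theta(F')$.

Proposition~\ref{prop:unlink} excludes $n<n'$, so $n=n'$ by symmetry. It then gives a sheet
$F_{K'}$ in the $R$-neighborhood of $\Phi(F_K)$. In the same way, some sheet lies uniformly
close to $\Psi(F_{K'})$, and therefore to $F_K$. By Lemma~\ref{lem:sheets}(3), that sheet is
$F_K$. This bounds the Hausdorff distance. The same lemma shows that $K'$ is unique and that
$\Psi$ induces the inverse of $K\mapsto K'$.
\end{proof}

\section{Rigidity}\label{sec:rigid}

We prove the following uniform version of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:uniform}
Let $S,S'$ have non-exceptional signatures. Every $\eta$-coarse equivalence
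$\Phi:\M(S)\to\M(S')$ is within distance $C$ of the map induced by a homeomorphism
$h:S\to S'$, where $C$ depends only on $S$, $S'$ and $\eta$. Up to isotopy, $h$ is the only
homeomorphism at bounded distance from $\Phi$.
\end{theorem}

\subsection{From sheets to curves}

By Theorem~\ref{thm:sheets} and Lemma~\ref{lem:sheets}(2), $\Phi$ induces on each sheet a
coarse equivalence between finite-type mapping class groups. These groups are finitely
generated, so it is a quasi-isometry, with constants independent of the sheet. By
Theorem~\ref{thm:bkmm} we have $g=g'$, and there are homeomorphisms $h_K:K\to K'$ and a
constant $C=C(S,S',\eta)$ with
\begin{equation}\label{eq:hK}
d(\Phi\mu,h_K\mu)\leq C\qquad(\mu\in F_K).
\end{equation}
It remains to assemble the $h_K$. Call a bijection $\cN(S)\to\cN(S')$ a \textit{core
isomorphism} if it and its inverse agree, on the curves of each core, with a homeomorphism
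onto a core.

\begin{lemma}\label{lem:phi}
The maps $h_K$ define a core isomorphism $\varphi:\cN(S)\to\cN(S')$. For each
$\alpha\in\cN(S)$, the maps $h_K$ with $\alpha\subset K$ either all preserve or all reverse
orientation.
\end{lemma}

\begin{proof}
Let $\alpha$ lie in cores $K_1,K_2$, and take $\mu_i\in F_{K_i}$. The distance between
$T_\alpha^k\mu_1$ and $T_\alpha^k\mu_2$ does not depend on $k$. Put
$\alpha_i=h_{K_i}\alpha$, and let $\epsilon_i=\pm1$ record the effect of $h_{K_i}$ on
orientation. By \eqref{eq:hK}, the markings $T_{\alpha_i}^{\epsilon_ik}h_{K_i}\mu_i$, for
$i=1,2$, stay at bounded distance as $k\to\infty$. Projecting to $\alpha_1$, as in the proof
of Lemma~\ref{lem:sheets}(4), gives $\alpha_1=\alpha_2$ and $\epsilon_1=\epsilon_2$. So
$\varphi$ is well defined. The same argument shows that a coarse inverse of $\Phi$ induces
the inverse of $\varphi$.
\end{proof}

\subsection{Core automorphisms}

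Call $\alpha\in\cN$ \textit{good} if $g=0$ or if $\alpha$ is non-separating. For $g\geq1$,
every non-separating curve lies in a core. For $g=0$, the good curves are exactly those with
at least two maximal ends on each side.

We will use a triangulation $\Theta$ of $\Sigma$ with vertex set $P$. For $g=0$, take any
simplicial triangulation. For $g\geq1$, glue opposite sides of a $4g$-gon, draw all the
diagonals from one corner, and add the other $n-1$ vertices by successively coning off
triangles. Then every edge that is a loop is non-zero in $H_1(\Sigma;\Z/2)$. If two sides of
a triangle are loops, so is the third, and hence the two are not homologous modulo $2$.

\begin{lemma}\label{lem:triangle}
Let $e,e'$ be two sides of a triangle of $\Theta$. The curves in $\Sigma^\circ$ that are
disjoint from at least one of $e,e'$ fill $\Sigma^\circ$, and only the identity of
$\Map^\pm(\Sigma^\circ)$ fixes all of them.
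\end{lemma}

\begin{proof}
Let $N_e$ be the complement in $\Sigma^\circ$ of a regular neighborhood of the closed edge
$e$. It is connected. Counting boundary circles as punctures, it has type $(g,n-1)$, or
$(g-1,n+1)$ if $e$ is a loop. Since $2g+n\geq5$, it has positive complexity and is not a
one-holed torus. So a curve that crosses no curve disjoint from $e$ is a boundary curve of
$N_e$. If $e$ is not a loop, then $\partial N_e$ is a separating curve that determines $e$.
If $e$ is a loop, then $\partial N_e$ consists of two non-isotopic curves homologous to $e$
in $\Sigma$. Thus $N_e$ and $N_{e'}$ share no boundary curve, and the curves in question
fill.

A mapping class fixing all of them has finite order, so it is represented by an isometry of
a hyperbolic metric. This isometry preserves $N_e$ and fixes every curve in it, including
each boundary curve. The only non-trivial mapping classes of the interior of $N_e$ that fix
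every curve are the hyperelliptic involutions of the four-holed sphere and the two-holed
torus, and these preserve no hole \cite[\S3.4]{fm}. So the isometry is the identity on $N_e$,
and hence everywhere.
\end{proof}

\begin{lemma}\label{lem:star}
Let $\alpha$ be good, and let $\psi:\cN\to\cN$ be a core isomorphism that fixes every curve
of every core containing $\alpha$. Then $\psi$ is the identity.
\end{lemma}

\begin{proof}
Call a core \textit{fixed} if $\psi$ fixes all of its curves, and let $K$ be any core. Cover
$E$ by finitely many disjoint disks that miss $K\cup\alpha$, each containing at most one
point of $P$, and collapse each disk to a point. This gives $\Sigma$ with a finite set
$P\sqcup Q$ of marked points. Every spine of $\Sigma^\circ$ that misses $Q$, taken up to
isotopy relative to $P\cup Q$, determines a core of $S$, and $K$ arises in this way.

In each component of $\Sigma\setminus\alpha$, choose a disk that contains exactly two points
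of $P$ and all the points of $Q$ in that component. There are two such disks if $g=0$, and
one otherwise. The triangulation $\Theta$ has an edge with distinct endpoints, and two
disjoint such edges if $g=0$. After moving $\Theta$ by a homeomorphism, we may assume that the
disks are neighborhoods of these edges, and that the trivalent graph $\Gamma$ dual to $\Theta$
meets each disk in one arc passing through all of its points of $Q$.

Let $\Conf$ denote the space of unordered configurations of $|Q|$ points, and let
$\mathcal C$ be the preimage of $\Conf(\Gamma)$ in the universal cover of
$\Conf(\Sigma^\circ)$, based at $Q$. We claim that $\mathcal C$ is connected. Indeed,
$\Conf(\Gamma)$ is connected, and its fundamental group surjects onto the braid group of
$\Sigma^\circ$. To see the latter, view $\Sigma^\circ$ as a disk with bands, obtained by
thickening a maximal tree of $\Gamma$ and the remaining edges. The braid group is generated by
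the standard half-twists in the disk and by braids in which one point runs through one band.
The former are realized in $\Gamma$ by exchanging points at a trivalent vertex, and the latter
by moving one point while the others wait on a different band.

Consider a point of $\mathcal C$ whose configuration avoids the vertices of $\Gamma$. Dragging
the configuration back to $Q$ turns $\Gamma$ into a spine through $Q$. Pushing this spine to
one side or the other at each point of $Q$ gives $2^{|Q|}$ cores, which we call the
\textit{corners} of the point. The core $K$ is a corner of some point: it has a spine isotopic
to $\Gamma$ in $\Sigma^\circ$, and the points of $Q$ can be moved within their faces onto that
spine. Every corner of the basepoint contains $\alpha$, because $\alpha$ is carried by the part
of $\Gamma$ outside the chosen disks. So these corners are fixed.

Since $\mathcal C$ is connected, it remains to show that the property of having only fixed
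corners persists when one point passes through a vertex of $\Gamma$. Let $e,e',e''$ be the
sides of the dual triangle, and suppose that the point moves from the edge dual to $e$ to the
edge dual to $e'$. Choose sides for all the other points. Placing the moving point in the three
sectors at the vertex gives three cores, and the two adjacent to the edge dual to $e$ are
fixed. The spine of the third core $K_1$ agrees with the spine of one of these away from the
edge dual to $e'$, and with that of the other away from the edge dual to $e''$. So $\psi$ fixes
every curve of $K_1$ that is disjoint in $\Sigma^\circ$ from $e'$ or from $e''$. By
Lemma~\ref{lem:triangle} these curves fill $K_1$, so $\psi$ is given on $K_1$ by a
homeomorphism of $K_1$ to itself. The same lemma shows that $K_1$ is fixed.
\end{proof}

Give $\Sym(\cN)$ the topology of pointwise convergence.

\begin{lemma}\label{lem:dense}
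The twists about good curves generate a dense subgroup of $\PMap(S)$. The action on $\cN$
embeds $G$ as a closed topological subgroup of $\Sym(\cN)$.
\end{lemma}

\begin{proof}
Exhaust $S$ by compact subsurfaces $W$ that contain a core and whose faces are disks containing
ends. We claim that the good twists in $W$ generate $\PMap(\inter W)$. For $g\geq1$, this group
is generated by non-separating twists \cite[Ch.~4]{fm}. For $g=0$, it is generated by twists
about curves enclosing two faces $x,y$. If both faces meet $P$, such a curve is good. Otherwise,
choose a disjoint disk $z$ enclosing two other faces that meet $P$. The lantern relation for
$x,y,z$ writes the given twist in terms of twists about four curves, each enclosing two or three
maximal ends. These are good because $n\geq5$, which proves the claim. In finite genus the
compactly supported classes are dense in $\PMap(S)$ \cite{pv}, so the first assertion follows.

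The curves of $\cN$ in $W$ form a non-empty set invariant under all twists in $W$, so finitely
many of them fill $W$. The pointwise stabilizer of such a finite set preserves $W$ and has
finite image in $\Map^\pm(\inter W)$. After enlarging the finite set, this stabilizer fixes
every curve of $\cN$ in $W$. Its image then commutes with the good twists, so by the claim it
fixes every curve in $W$. By the Alexander method, the subgroups fixing every curve in $W$ form
a neighborhood basis of the identity in $G$. Hence $G\to\Sym(\cN)$ is a topological embedding,
and its image is closed because $G$ is Polish.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Let $\varphi$ be given by Lemma~\ref{lem:phi}. Let $\alpha$ be good, and let $\epsilon=\pm1$
record the effect on orientation of the maps $h_K$ with $\alpha\subset K$. The core isomorphism
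$\varphi^{-1}T_{\varphi\alpha}^{-\epsilon}\varphi T_\alpha$ fixes every curve of every core
containing $\alpha$. By Lemma~\ref{lem:star},
\[\varphi T_\alpha\varphi^{-1}=T_{\varphi\alpha}^{\epsilon}\quad\text{in }\Sym(\cN(S')).\]
By Lemma~\ref{lem:dense}, conjugation by $\varphi$ therefore maps $\PMap(S)$ into $\PMap(S')$.
By symmetry it is an isomorphism, and by Theorem~\ref{thm:bdr} it is induced by a homeomorphism
$h:S\to S'$.

The core isomorphism $h^{-1}\varphi$ commutes with $\PMap(S)$. For $\beta\in\cN$, choose a core
$K$ containing $\beta$ and a curve $\gamma\subset K$ crossing it, and let $\beta',\gamma'$ be the
images of $\beta,\gamma$ under $h^{-1}\varphi$. The image of $T_\beta^k\gamma$ equals both
$T_\beta^k\gamma'$ and $T_{\beta'}^{\pm k}\gamma'$, for every $k$. Projecting to $\beta'$ gives
$\beta'=\beta$. Thus $h=\varphi$ on $\cN$. In particular $h\mu=h_K\mu$ for $\mu\in F_K$, and
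\eqref{eq:hK} is the required bound.

Two homeomorphisms at bounded distance on $\M$ agree on $\cN$, by the argument of
Lemma~\ref{lem:phi}. They are then isotopic by Lemma~\ref{lem:dense}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use orbit maps based at $\mu_0$ and $\mu_0'$ to transfer $\Phi$ to a coarse equivalence
$\M(S)\to\M(S')$, and apply Theorem~\ref{thm:uniform}. Then $\Phi(f)\mu_0'$ is uniformly close to
$hf\mu_0=(hfh^{-1})h\mu_0$. This marking is at the constant distance $d(h\mu_0,\mu_0')$ from
$(hfh^{-1})\mu_0'$. Uniqueness follows from the same computation.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
Part (1) is the case $S=S'$ of Theorem~\ref{thm:main}. For (2), let $A$ be a Polish group with a
coarse equivalence $\Phi:A\to\M$ and coarse inverse $\Psi$. Then $A$ is locally bounded
\cite[Cor.~3.26]{rosendal}, so it is covered by countably many translates of a coarsely bounded
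open set. We may therefore take $\Phi$ to be Borel.

The maps $\mu\mapsto\Phi(x\Psi(\mu))$, for $x\in A$, are $\eta$-coarse equivalences for a single
gauge $\eta$. By Theorem~\ref{thm:uniform}, each is within a fixed distance $C$ of a unique
$h_x\in G$. Uniqueness implies that $x\mapsto h_x$ is a homomorphism. It is a coarse equivalence,
since $h_x\mu_0$ is uniformly close to $\Phi(x)$. Its graph is defined by the countably many Borel
conditions $d(\Phi(x\Psi(\mu)),h_x\mu)\leq C$. Hence it is a Borel homomorphism of Polish groups,
and so it is continuous \cite[Thms.~9.10, 14.12]{kechris}.
\end{proof}

\begin{thebibliography}{BKMM12}

\bibitem[BQR26]{bnqr} A.~Bar-Natan, Y.~Qing, and K.~Rafi, \emph{The non-peripheral curve graph and
divergence in big mapping class groups}, arXiv:2603.21560.

\bibitem[BV26]{bnv} A.~Bar-Natan and Y.~Verberne, \emph{Hyperbolicity of big mapping class groups},
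arXiv:2611.37535.

\bibitem[BDR20]{bdr} J.~Bavard, S.~Dowdall, and K.~Rafi, \emph{Isomorphisms between big mapping
class groups}, Int. Math. Res. Not. (2020), no.~10, 3084--3099.

\bibitem[BKR26]{k3} R.~\.I.~Baykur, R.~C.~Kirby, and D.~Ruberman (eds.), \emph{K3: A new problem
list in low-dimensional topology}, Math. Surveys Monogr. 295, Amer. Math. Soc., 2026.

\bibitem[BKMM12]{bkmm} J.~Behrstock, B.~Kleiner, Y.~Minsky, and L.~Mosher, \emph{Geometry and
rigidity of mapping class groups}, Geom. Topol. \textbf{16} (2012), 781--888.

\bibitem[BM08]{bm} J.~Behrstock and Y.~Minsky, \emph{Dimension and rank for mapping class groups},
Ann. of Math. \textbf{167} (2008), 1055--1077.

\bibitem[Bj\"o95]{bjorner} A.~Bj\"orner, \emph{Topological methods}, Handbook of combinatorics,
Elsevier, 1995, 1819--1872.

\bibitem[DHL26]{dhl} G.~Domat, H.~Hoganson, and R.~A.~Lyman, \emph{Coarse geometry of homeomorphism
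groups: Classifying countable Stone spaces}, arXiv:2607.01196.

\bibitem[FM12]{fm} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton
Univ. Press, 2012.

\bibitem[GRV21]{shift} C.~Grant, K.~Rafi, and Y.~Verberne, \emph{Asymptotic dimension of big mapping
class groups}, preprint, 2021.

\bibitem[Ham05]{ham} U.~Hamenst\"adt, \emph{Geometry of the mapping class groups III:
Quasi-isometric rigidity}, arXiv:math/0512429.

\bibitem[HOP14]{hop} S.~Hensel, D.~Osajda, and P.~Przytycki, \emph{Realisation and dismantlability},
Geom. Topol. \textbf{18} (2014), 2079--2126.

\bibitem[Kec95]{kechris} A.~S.~Kechris, \emph{Classical descriptive set theory}, Springer, 1995.

\bibitem[KS25]{ks} M.~C.~Kopreski and G.~Shaji, \emph{Geometric models and asymptotic dimension for
infinite-type surface mapping class groups}, arXiv:2508.06679.

\bibitem[LMS11]{lms} C.~J.~Leininger, M.~Mj, and S.~Schleimer, \emph{The universal Cannon--Thurston
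map and the boundary of the curve complex}, Comment. Math. Helv. \textbf{86} (2011), 769--816.

\bibitem[MR23]{mannrafi} K.~Mann and K.~Rafi, \emph{Large-scale geometry of big mapping class
groups}, Geom. Topol. \textbf{27} (2023), 2237--2296.

\bibitem[MM00]{mm} H.~Masur and Y.~Minsky, \emph{Geometry of the complex of curves II: Hierarchical
structure}, Geom. Funct. Anal. \textbf{10} (2000), 902--974.

\bibitem[PV18]{pv} P.~Patel and N.~G.~Vlamis, \emph{Algebraic and topological properties of big
mapping class groups}, Algebr. Geom. Topol. \textbf{18} (2018), 4109--4142.

\bibitem[PS12]{ps} P.~Przytycki and J.~Schultens, \emph{Contractibility of the Kakimizu complex and
symmetric Seifert surfaces}, Trans. Amer. Math. Soc. \textbf{364} (2012), 1489--1508.

\bibitem[Ric63]{richards} I.~Richards, \emph{On the classification of noncompact surfaces}, Trans.
Amer. Math. Soc. \textbf{106} (1963), 259--269.

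\bibitem[Ros21]{rosendal} C.~Rosendal, \emph{Coarse geometry of topological groups}, Cambridge
Tracts in Math. 223, Cambridge Univ. Press, 2021.

\bibitem[SC20]{anschel} A.~Schaffer-Cohen, \emph{Graphs of curves and arcs quasi-isometric to big
mapping class groups}, arXiv:2006.14760.

\bibitem[Web20]{webb} R.~C.~H.~Webb, \emph{Contractible, hyperbolic but non-CAT(0) complexes}, Geom.
Funct. Anal. \textbf{30} (2020), 1439--1463.

\end{thebibliography}

\end{document}
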